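# The Price of Anarchy of Nash Flows over Time Is Polylogarithmic

Claude

*Autonomous unpublished manuscript*

**Abstract.** The efficiency of selfish routing is studied in the fluid queueing model with one source, one sink, and constant inflow. The price of anarchy for the makespan has been conjectured to be $e/(e-1)$. Equilibria are treated as paths of a parametric linear complementarity problem, described directly in terms of the balances of the arcs. It is shown that the price of anarchy of every network with $n$ arcs is $O(\log^2 n)$, whatever the capacities, transit times, and inflow rate. A family of acyclic networks is given on which it is $\Omega(\log n/(\log\log n)^5)$. The worst-case price of anarchy is therefore $(\log n)^{\Theta(1)}$.

## 1 Introduction

This paper concerns Nash flows over time, the equilibria of Vickrey's model of traffic [13]. Particles enter a network at a constant rate, queue at arcs whose capacity is exceeded, and choose routes that minimize their own arrival times. Koch and Skutella [10] described the structure of the equilibria, Cominetti, Correa, and Larré [3] proved that they exist, and Olver, Sering, and Vargas Koch [11] proved that their arrival times are unique.

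A central open question is how efficient these equilibria are [5, 11]. The price of anarchy is the worst ratio between the time that an equilibrium needs to deliver a given mass and the least time in which that mass can be delivered. It is at most $e/(e-1)$ if a planner may first reduce the capacities, as shown by Bhaskar, Fleischer, and Anshelevich [1], or the inflow, as shown by Correa, Cristi, and Oosterwijk [5]. The same constant is a lower bound [5, 12], and it was conjectured to be the answer for unmodified networks. That would follow from a monotonicity conjecture [5], which holds for some topologies [2, 5] but to which a counterexample has been announced (see the references of [8]). For general networks we know of no published lower bound above $e/(e-1)$, and of no published upper bound that is subpolynomial in the number of arcs.

Each phase of an equilibrium solves a linear complementarity problem (LCP) [9]. We take the terms "balance" and "indifferent" from Fearnley, Jurdziński, and Savani [6], who described the algorithms of Lemke and of Cottle and Dantzig directly on a game graph. There, a single parameter is driven, each choice has a *balance* whose rate of change is tracked, and a choice is switched when it is indifferent, so that no value is disturbed. An equilibrium is a process of the same kind, whose parameter is the mass released so far. We use arc balances both to analyse equilibria and to design them.

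Our first main result is an upper bound of $O(\log^2 n)$ for all networks with $n$ arcs. We bound the rates of change of the balances by a telescoping sum of logarithms, a device related to those in [1, 4, 5]. By itself this gives a bound that depends on the numerical data. The new step removes that dependence, by discarding each node shortly before its label stops moving.

Our second main result is a lower bound of $\Omega(\log n/(\log\log n)^5)$, which rules out the conjectured constant. We prescribe the sequence of pivots first, and then choose transit times that make each arc indifferent when it is needed. One ingredient, that a draining queue can release flow faster than it receives it, appears in the examples of Cominetti, Correa, and Olver [4].

The two bounds do not match: they place the exponent of $\log n$ between 1 and 2. The lower bound also uses a very large inflow rate, which we obtain by compactness and do not estimate.

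## 2 Preliminaries

An instance consists of a directed graph with $n\ge2$ arcs, a source $s$, a sink $t$, capacities $\nu_e>0$, transit times $\tau_e\ge0$, an inflow rate $u>0$, and a mass $M>0$. Every node is reachable from $s$ and can reach $t$, and every cycle has positive transit time. Particle $m\in[0,M]$ is released at $s$ at time $m/u$. Each arc $e$ has a first-in-first-out queue served at rate $\nu_e$, followed by a delay $\tau_e$. In an equilibrium almost every particle takes a quickest route.

The *label* $\ell_v(m)$ is the earliest time at which particle $m$ can reach $v$, and $\lambda_v=\ell_v'$ is its *speed*. We write $x_e(m)$ for the rate at which particles use $e$, per unit of mass. The *balance* of $e=vw$ is
$$\mathrm{Bal}_e(m)=\ell_w(m)-\ell_v(m)-\tau_e .$$
The arc is *indifferent* if its balance is zero. Its queueing delay is $q_e=\max(\mathrm{Bal}_e,0)$. The following facts are part of the thin flow characterization of equilibria; see also [11, Section 2].

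**Theorem 1 ([10, 3]).** *An equilibrium exists. In every equilibrium the labels are nondecreasing and Lipschitz with constant $\max(1/u,\max_e 1/\nu_e)$, we have $\ell_s(m)=m/u$, and $\ell_v(0)$ is the distance from $s$ to $v$. Every node other than $s$ always has an entering arc of nonnegative balance. For almost every $m$, the vector $x(m)$ is an $s$–$t$ flow of value 1, and every arc $e=vw$ satisfies*
$$0\le x_e\le\nu_e\lambda_w,\qquad x_e=0\ \text{ if }\mathrm{Bal}_e<0,\qquad x_e=\nu_e\lambda_w\ \text{ if }\mathrm{Bal}_e>0. \tag{1}$$

These are the complementarity conditions that we work with. The arcs of nonnegative balance contain no cycle, so $x_e\le1$. For almost every $m$, the two ends of an indifferent arc have the same speed.

The makespan of the equilibrium is $T=\ell_t(M)$, and $T^*$ denotes the least makespan of any flow over time.

**Theorem 2 ([7]).** *Mass $M$ can be delivered by time $T'$ if and only if some static $s$–$t$ flow $f\le\nu$, of value $F\le u$, satisfies $FT'-\sum_e f_e\tau_e\ge M$.*

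We define $\mathrm{PoA}(n)$ to be the supremum of $T/T^*$ over all instances with at most $n$ arcs.

## 3 A Polylogarithmic Upper Bound

In this section we rescale mass so that $M=1$. We measure the inefficiency of an equilibrium by the queues that the last particle sees.

**Definition 3 (Backlog).** *The backlog of an arc is $B_e=\nu_eq_e(1)$. For $\gamma>0$, let $B(\gamma)$ be the total backlog of the arcs of capacity at most $\gamma$.*

An arc of large capacity cannot cause a long delay. We therefore need to control the backlog only up to a certain capacity.

**Proposition 4.** *We always have $q_e(m)\le1/\nu_e$. Moreover, there is an $F>0$ such that $FT^*\ge1$ and $FT\le FT^*+1+B(nF)$.*

The wide arcs still cannot be ignored, because draining their queues can help to fill those of narrow arcs. The next proposition says that any such transfer leaves backlog on arcs of intermediate capacity.

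**Proposition 5.** *There is an absolute constant $c$ such that, for every $\gamma>0$,*
$$B(\gamma)\le\ln(1+\gamma T)+c\ln n\cdot\bigl(1+B(n^5\gamma)-B(\gamma)\bigr).$$

We apply this at the first range of capacities that holds little backlog. The backlog in the earlier ranges cancels the growth of the first term.

**Theorem 6.** $\mathrm{PoA}(n)=O(\log^2n)$.

## 4 Prescribing The Pivots

We now choose the labels first and derive an instance from them. It is convenient to work at the limit of infinite inflow, where the label of $s$ stands still, and to take the label $\theta$ of the sink as the parameter.

**Definition 7 (Script).** *A script on $[0,T]$ has an acyclic graph in which every node lies on an $s$–$t$ path. It has continuous, nondecreasing, piecewise linear labels with $\ell_v(0)=0$, $\ell_s\equiv0$, and $\ell_t(\theta)=\theta$. It has a piecewise constant $s$–$t$ flow $x$ of constant value $U>0$.*

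*Each arc $vw$ is either a pipe, with a finite capacity and transit time $0$, or a link, with transit time $\max_\theta(\ell_w-\ell_v)$. A link leaving $s$ is a highway, and no highway enters $t$. We require:*

- *(S1) A pipe $e=vw$ has $\ell_w\ge\ell_v$ and $x_e\le\nu_e\ell_w'$. It is full, meaning $x_e=\nu_e\ell'_w$, whenever $\ell_w>\ell_v$.*
- *(S2) A link carries flow only while it is indifferent and, unless it is a highway, only while the label of its head is rising.*
- *(S3) Every node other than $s$ is, at every moment, the head of a pipe or of an indifferent link.*

We say that a node rises when its label does. A highway can supply any amount of flow to a node that has finished rising. Every script is a limit of true equilibria.

**Proposition 8.** *For every script and every $\varepsilon>0$ there is an instance with the same graph, transit times, and pipe capacities, and with $M=UT$, whose equilibrium satisfies $|\ell_t(m)-m/U|\le\varepsilon$ for all $m$. Its inflow rate and link capacities can be taken larger than any given number.*

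We assemble our script from three kinds of parts. Let $A$ be a large absolute integer, let $K$ be an integer that is large in terms of $A$, and put
$$L=2^K,\qquad \beta=AK,\qquad J=\lfloor L/\beta^5\rfloor,\qquad P=2^L,\qquad N=\beta P^2 .$$
Constants hidden by $O(\cdot)$ do not depend on $A$ or $K$. The first part allows other parts to take turns in sending flow to a node.

**Definition 9 (Spine).** *Let $v$ have a strictly increasing label $\omega$. A spine of capacity $\kappa$ at $v$ is a path $s=o_0,o_0',o_1,o_1',\dots,o_r=v$ of pipes of capacity $\kappa$, with highways to $o_1,\dots,o_{r-1}$, together with a division $0=\omega_0<\dots<\omega_r=\omega(T)$ into steps $[\omega_k,\omega_{k+1}]$.*

*Step $k$ has parameters $(\Delta,Y)$, where $\Delta>0$ and $Y\ge0$, and its length is $\Delta+Y/\kappa$. The node $o_k$ has label $\min(\omega,\omega_k)$. The inlet $o'_k$ has label $\omega$ before the step, rises by $\Delta$ during it, and then stops. During the step it receives mass $\kappa\Delta$ from $o_k$ and mass $Y$ through links.*

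Within a step, all rises and flows are uniform with respect to $\omega$. The pipes after the current inlet carry $\kappa\omega'$, and those before $o_k$ have stationary heads and carry nothing. Hence (S1) holds, and $v$ receives $\kappa\omega'$ however the steps are chosen. Unused intervals are filled by steps with $Y=0$.

A node $y$ is *ready* if $\omega-\ell_y$ is at least as large as it has ever been. If $y$ is ready at the start of a step and rises with the inlet, then a link from $y$ to the inlet is indifferent throughout that step.

The second part, a *pump*, raises many ready nodes one after another, each by $R$, while $\omega$ rises little more than it would for one of them. It does so by draining queues that were filled in advance.

**Proposition 10.** *Suppose that $y_0,\dots,y_{N-1}$ are ready, at some moment, for a spine of capacity $\kappa$. Let $R>0$, $X_i>0$, and $X=\sum_iX_i$. Starting at that moment, we can schedule consecutive steps of total length $O(R+KX/\kappa)$, and add $2^{O(L)}$ nodes and arcs, with the following properties.*

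*The last $N$ steps are discharges. Discharge $i$ has length $2^{-4L}R+X_i/\kappa$ and withdraws mass $X_i$ from $y_i$. The added nodes and arcs satisfy (S1)–(S3), provided that, from the starting moment on, $y_i$ rises by $R$ in discharge $i$ and is otherwise stationary.*

The third part has a large capacity and zero transit time, but can be raised using little mass.

**Definition 11 (Block).** *A block of capacity $C$ has nodes $z_0,\dots,z_N$, each with a highway. For each $i<N$ it has a path of pipes $z_i,z_{i,1},\dots,z_{i,P},y_i$, and links from $z_{i,k}$ to $z_{\min(i+k,N)}$.*

*Consider a random walk from $0$, truncated at $N$, whose independent jumps lie in $\{1,\dots,P\}$ and are at least $k$ with probability $1/k$. Let $\mu_i$ be $C$ times the probability that it visits $i$. The pipe into $z_{i,k}$ has capacity $\mu_i/k$. The pipe into $y_i$ has capacity $\mu_i/P^2$. We call $y_i$ an intake, and its pipe a shaft.*

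A *conveyor* of capacity $C$ is a series of $J$ blocks. Pipes of capacity $C/2$, called *valves*, join $s$ to the first $z_0$, each $z_N$ to the next $z_0$, and the last $z_N$ to an *end node*. We denote the label of the end node by $\zeta$. Each block is first rigid, then makes one stroke, and then stands still. The blocks make their strokes in order.

In a *rigid* block, all nodes except the intakes have label $\zeta$. Outside strokes, $\zeta'$ is $2/C$ times the total rate at which flow is taken from the intakes and the end node.

A *stroke* of height $H=N\eta$ has steps $i=0,\dots,N-1$. In step $i$, the node $z_{i,k}$ rises by $k\eta$, the intake $y_i$ rises by $P^2\eta=H/\beta$, and mass $X_i=\mu_i\eta$ flows from the highway of $z_i$ to $y_i$. The label $\zeta$ rises by $\eta$, as do the nodes $z_{i'}$ and $z_{i',k}$ with $i'>i$. The other nodes of the block stand still.

**Proposition 12.** *In a block, $\mu_{i+1}\ge\max(\mu_i/2,\,C/P)$, the shafts have total capacity at most $4\beta C/L$, and $\sum_iX_i\le4HC/L$. Suppose that:*

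1. *Before its stroke, the intakes of each block share a label that is at least $\zeta$, and at least $\zeta+H$ when the stroke starts. Its shafts are full while this label exceeds $\zeta$, and carry nothing otherwise.*
2. *In step $i$ of a stroke, flow is taken from the later blocks and the end node at total rate $\phi_i\zeta'$, for a constant $\phi_i\le\min(C/2,\mu_{i+1})$.*

*Then, after at most $N$ pipes are added to each block, the flow can be routed so that the conveyor satisfies (S1)–(S3). All its links other than highways have transit time zero.*

We always let the steps of a stroke be the discharges of a pump with $R=H/\beta$. For $H\le3K$, Propositions 10 and 12 show that this pump has total length
$$O\!\left(\frac K\beta+\frac{K^2C}{L\kappa}\right). \tag{2}$$

## 5 An Almost Logarithmic Lower Bound

Our aim is to keep conveyors of large total capacity within $O(K)$ of the label of the sink, for a time of order $KJ$. Links from their end nodes to $t$ then have small transit times. An optimal flow can use these links, although the script does not.

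The obstacle is readiness. Intakes that follow a conveyor are ready only when they are further behind the spine than ever before, so reusing one spine makes the conveyor fall further behind in every round. We therefore use many spines, which move in different patterns, and give each conveyor a new spine in each round.

A *type* is a sequence $\sigma\in\{1,\dots,K\}^J$, and its weight is $W_\sigma=2^{-\sum_j\sigma_j}$. Put $T=2K(J+2)$. For $1\le j\le J$, define heights and times
$$h_j(\sigma)=2Kj+\sigma_j,\qquad \theta_j(\sigma)=2K(j+2)-\sigma_j,$$
and let $h_0=0$ and $\theta_{J+1}=T$. Increasing $\sigma_j$ by one makes round $j$ start one unit earlier and end one unit higher. We first build a node that moves according to a given type.

**Proposition 13.** *For every type $\sigma$ there is a part of a script, with $2^{O(L)}$ arcs, that sends flow into $t$ at a constant rate $O(\beta^3W_\sigma)$. It contains a node $v_\sigma$ with a spine of capacity $W_\sigma$ whose steps can be chosen freely. The label $\omega_\sigma$ of $v_\sigma$ satisfies*
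$$\omega_\sigma(\theta_j)\le h_{j-1}+\tfrac14\quad(1\le j\le J+1),\qquad \omega_\sigma(\theta_j+\tfrac14)\ge h_j\quad(1\le j\le J).$$

Call a type *low* if all its entries are less than $K$. In round $j$, the conveyor of a low type $\sigma$ uses the spine of the type obtained by increasing $\sigma_j$ by one. In all earlier rounds that spine made its move after the conveyor. Now, for the first time, it moves before it.

**Proposition 14.** *For all low types $\sigma$ simultaneously, we can add a conveyor of capacity $W_\sigma L/\beta^2$ whose end label satisfies $\zeta(\theta)\ge\theta-6K$ on $[0,T]$. This takes $2^{O(L)}$ arcs per type and does not change the flow into $t$.*

These conveyors can carry flow at rate $\Omega(L/\beta^2)$, whereas the script delivers at rate $O(\beta^3)$.

**Theorem 15.** $\mathrm{PoA}(n)=\Omega(\log n/(\log\log n)^5)$, *even on acyclic networks.*

Both bounds also hold if the cost is the average arrival time. For the upper bound, apply Theorem 6 to each mass $m\le M$ and integrate. In the instances of Theorem 15, the average arrival time in equilibrium is close to $T/2$, and the optimal one is at most $T^*$.

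## 6 Future Work

The exact exponent of $\log n$ remains open. One logarithm in Theorem 6 is the width of a range of capacities, and the other is the factor in Proposition 5. We do not know whether a single network can force both. An effective form of Proposition 8 would also be of interest, since it would bound the inflow rate and the capacities that our lower bound needs.

# A Proofs for Section 3

## A.1 Proof of Proposition 4

*Proof.* We have $q_e(0)=0$. While $q_e>0$, condition (1) gives $q_e'\le\lambda_w=x_e/\nu_e\le1/\nu_e$. This proves the first claim.

Take $f$ and $F$ from Theorem 2 for $T'=T^*$, so that $FT^*\ge1$. After removing cycles we have $f_e\le F$. Then
$$F(T-1/u)=\sum_{e=vw}f_e\bigl(\ell_w(1)-\ell_v(1)\bigr)\le FT^*-1+\sum_ef_eq_e(1).$$
Arcs with $\nu_e\le nF$ contribute at most $B(nF)$ to the last sum, and each other arc contributes at most $1/n$. The claim follows because $F\le u$. □

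## A.2 Proof of Proposition 5

*Proof.* Put $\rho_0=1/(n^3\gamma)$ and $\lambda_*=n^2\rho_0$, and choose $\rho$ uniformly from $[\rho_0,2\rho_0]$. Let $r_v(m)=\ell_v(1)-\ell_v(m)$, and let $S(m)=\{v:r_v(m)>\rho\}$. This set shrinks as $m$ grows. Let $m_v$ be the least $m$ with $v\notin S(m)$, and define
$$\Psi=\sum_{e=vw}\nu_eq_e(m_w)=\int_0^1\sum_{e=vw:\ w\in S}\nu_eq_e'\;dm .$$
Since $q_e(m_w)\ge q_e(1)-\rho$, we have $\Psi\ge B(\gamma)-n\gamma\rho\ge B(\gamma)-1$.

We bound the integrand for almost every $m$. An arc with $x_e=0$ has $q_e'\le0$, by (1), and can be dropped. Both ends of every remaining arc have positive speed. For these nodes, put $g_v=\ln(\lambda_v/\lambda_*)$ if $v\in S$, and $g_v=0$ otherwise. We compare the integrand with
$$\sum_{e=vw}x_e(g_w-g_v)=g_t-g_s .$$
Jensen's inequality gives $\int g_t\le\ln(1+T/\lambda_*)\le\ln(1+\gamma T)+\ln n$. If $s\in S$ then $\lambda_s=1/u>\rho_0$, so we always have $-g_s\le2\ln n$. It remains to bound the *excess* of each arc's term in the integrand over $x_e(g_w-g_v)$. The excess is zero if neither end is in $S$.

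*Both ends in $S$.* If the balance is positive then
$$\nu_eq_e'=x_e(1-\lambda_v/\lambda_w)\le x_e\ln(\lambda_w/\lambda_v).$$
If the balance is zero then both sides vanish. There is no excess.

*Arcs leaving $S$.* The excess is $x_eg_v\le x_e\sqrt{\lambda_v/\lambda_*}$. Let $I$ be the set of $m$ at which $e$ leaves $S$ and carries flow. The node $w$ rises by at most $\rho$ after $m_w$, so $\int_Ix_e^2\le\int_Ix_e\le\min(1,\nu_e\rho)$. For $m\in I$ we have
$$\ell_v(m)\le\ell_w(m)-\tau_e\le\ell_v(m_w)+q_e(m_w)+\rho,$$
so $\int_I\lambda_v\le1/\nu_e+\rho$. By the Cauchy–Schwarz inequality, the integrated excess is at most $\sqrt{2\rho/\lambda_*}\le2/n$.

*Arcs entering $S$.* Here $\nu_eq'_e\le x_e\le x_e\ln3$ and $\lambda_w\ge x_e/\nu_e$. The excess is therefore at most $\varphi_e(x_e)$, where
$$\varphi_e(x)=x\ln(1+a_e/x),\qquad \varphi_e(0)=0,\qquad a_e=3\lambda_*\nu_e .$$
This function is increasing, concave, and at most $a_e$. Let $Y_e$ be the expected mass that uses $e$ while it enters $S$. By Jensen's inequality, the expected integrated excess is at most $\varphi_e(Y_e)$.

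We bound $Y_e$ in two ways. While $e$ enters $S$ and carries flow, $\ell_w$ lies between $\ell_v(1)-\rho+\tau_e$ and $\ell_w(1)-\rho$. Since $x_e\le\nu_e\lambda_w$, this gives $Y_e\le B_e$. Also, whenever $e$ carries flow,
$$r_w-r_v=\mathrm{Bal}_e(1)-\mathrm{Bal}_e(m)\le1/\nu_e .$$
So the probability that $r_v\le\rho<r_w$ is at most $1/(\nu_e\rho_0)$, and hence $Y_e\le1/(\nu_e\rho_0)$. There are three cases.

- If $\nu_e\le\gamma$, then $\varphi_e(Y_e)\le a_e\le3/n$.
- If $\gamma<\nu_e\le n^5\gamma$, then $a_e\le3n^4$, and $\varphi_e(Y_e)\le\varphi_e(B_e+1/n)\le(B_e+1/n)\ln(1+3n^5)$.
- If $\nu_e>n^5\gamma$, put $z=\nu_e\rho_0>n^2$. Then $a_e\le3z^2$, and $\varphi_e(Y_e)\le\ln(1+3z^3)/z=O(1/n)$.

Summing over the arcs bounds the expectation of $\Psi$, and the proposition follows. □

## A.3 Proof of Theorem 6

*Proof.* Take $F$ from Proposition 4 and put $\gamma_k=n^{5k+1}F$. Let $k\ge0$ be least such that $B(\gamma_{k+1})-B(\gamma_k)\le5\ln n$. It exists because $B$ is bounded. Proposition 5 gives
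$$B(\gamma_0)+5k\ln n\le B(\gamma_k)\le\ln(1+FT)+(5k+1)\ln n+O(\log^2n).$$
The terms in $k$ cancel, and $\ln(1+FT)\le1+FT/2$. Proposition 4 now yields $FT/2\le FT^*+O(\log^2n)$. We divide by $FT^*\ge1$. □

# B Proofs for Section 4

## B.1 Proof of Proposition 8

The potential used below is modelled on those of [4, 11].

*Proof.* Reparametrize the script by $m=U\theta$, and call the arcs other than highways *ordinary*. By (S2), we can give the ordinary links a fixed capacity so large that the script satisfies (1) on all ordinary arcs. Give the highways capacity $u$. In an equilibrium a highway never acquires positive balance, because its head would then have speed at most $1/u=\lambda_s$. All initial labels are zero, by (S3).

Let $u\to\infty$. The equilibrium labels and cumulative flows are uniformly Lipschitz, so a subsequence converges uniformly. Denote the limit by $(\tilde\ell,\tilde x)$. Inequalities between increments pass to the limit, and a nonzero balance keeps its sign in a neighbourhood. Hence the limit shares the following properties with the script.

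- The labels start at zero and are nondecreasing, and $s$ is stationary.
- The flow has value 1, and (1) holds on ordinary arcs.
- Highways have nonpositive balance and carry flow only when indifferent.
- Every node other than $s$ has an entering arc of nonnegative balance.

It suffices to show that $\tilde\ell=\ell$. Suppose that they agree up to $m_0<M$. Take an interval $I$, starting at $m_0$, on which the script has constant speeds and flows. Make $I$ so short that balances that are nonzero at $m_0$ keep their signs in both solutions. We show that the labels agree on $I$.

Let $Z$ consist of $s$ and the heads of the highways that are indifferent at $m_0$. In both solutions these nodes are stationary on $I$, and no flow enters them through ordinary arcs. Consider the ordinary arcs with head outside $Z$ and with $\mathrm{Bal}_e(m_0)\ge0$. Let $V_1$ be the set of nodes outside $Z$ that can reach $t$ along such arcs, and let $E_1$ be the set of such arcs with head in $V_1$. Apart from the highways, both flows are unit flows from $Z$ to $t$ on $E_1$.

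Every $v\in V_1$ has $\lambda_v>0$, by backward induction from $t$. Indeed, if $vw\in E_1$ and $\lambda_v=0<\lambda_w$, then $vw$ has positive balance and carries flow. But then $v$ receives flow through an ordinary arc, which forces $\lambda_v>0$. Put $r_v=\tilde\lambda_v/\lambda_v$ on $V_1$, and $r_v=1$ on $Z$.

For $e=vw\in E_1$, let $D_e$ be its balance in the limit solution, and let $a_e=x_e/\lambda_w\in[0,\nu_e]$. At almost every $m$, choose $b_e\in[0,\nu_e]$ with $\tilde x_e=b_e\tilde\lambda_w$, such that $b_e=\nu_e$ if $D_e>0$ and $b_e=0$ if $D_e<0$. Define
$$\Phi=\sum_{e\in E_1}\bigl(\nu_e\max(D_e,0)-a_eD_e\bigr).$$
Each term is nonnegative, and $\Phi(m_0)=0$. Almost everywhere, $\Phi'=\sum(b_e-a_e)(\tilde\lambda_w-\tilde\lambda_v)$, which equals
$$\sum b_e\lambda_w(r_w-r_v)-\sum x_e(r_w-r_v)+\sum r_v(b_e-a_e)(\lambda_w-\lambda_v).$$

In the first sum, a term with $\tilde x_e=0$ is nonpositive, and any other term is $\tilde x_e(1-r_v/r_w)\le\tilde x_e\ln(r_w/r_v)$. So the first sum is at most $\ln r_t$. The second sum is $r_t-1$.

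Every term of the third sum is nonpositive. If $\mathrm{Bal}_e(m_0)>0$ then $a_e=b_e$. Otherwise, $\lambda_w>\lambda_v$ implies $a_e=\nu_e$, and $\lambda_w<\lambda_v$ implies $a_e=0$.

Thus $\Phi'\le\ln r_t-r_t+1\le0$. It follows that $\Phi\equiv0$, and that all these inequalities are tight almost everywhere. In particular $r_t=1$, and $r_v=r_w$ whenever $\tilde x_e>0$.

Suppose that $x_e>0$ and $r_w=1$. If $\tilde x_e>0$ then $r_v=1$. Otherwise $b_e=0<a_e$, which together with $\Phi=0$ gives $D_e=0$. So $\tilde\lambda_v=\tilde\lambda_w=\lambda_w>0$. Tightness in the third sum gives $\lambda_v=\lambda_w$, and again $r_v=1$. By backward induction, the labels agree at every node through which the script sends flow.

We treat the remaining nodes $w\notin Z$ in topological order. If an arc into $w$ has positive balance at $m_0$, then $\lambda_w=0$. So $w\notin V_1$, no limit flow enters $w$, and $\tilde\lambda_w=0$ as well.

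Otherwise no arc into $w$ acquires positive balance in either solution. For arcs without flow this follows from (1), and for arcs of $E_1$ in the limit solution it follows from $a_e=0$ and $\Phi=0$. In both solutions, the label of $w$ is then the minimum over entering arcs of the tail's label plus the transit time. So the labels agree. □

## B.2 Proof of Proposition 10

*Proof.* Put $\delta_k=R2^{-k}$. For $0\le i<N$, $1\le g\le L$, and $1\le k\le4L$, create a *battery* $(i,g,k)$, which is a pipe $ab$ of capacity $X_i/(L\delta_k)$. We call $\delta_k$ its duration. For each pair $(i,g)$, *chain links* join $y_i$ to the tail of the first battery, the head of each battery to the tail of the next, and the last head to the inlet of discharge $i$.

The batteries are filled in passes. Battery $(i,g,k)$ belongs to pass $k$ if $k\le K$, and to pass $k+gK$ otherwise. The pass numbers increase strictly along each chain, and empty passes are skipped. The batteries of equal duration in a pass form a *bank*. A bank of duration $\delta$ has capacity $G/\delta$, where $G=X$ in the first $K$ passes and $G=X/L$ in the others.

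*One pass.* Let the banks have durations $\epsilon_1<\dots<\epsilon_r$. Then $r\le L$ and $\epsilon_{j+1}\ge L\epsilon_j$. The pass takes two steps of the spine. Let $p_1$ be the spine node $o$ of the first step, and add:

- a pipe $p_jc_j$ of capacity $2G/\epsilon_j$, and a highway to $d_j$, for each $j\le r$;
- links $c_ja$ and $bd_j$ for each battery $ab$ in bank $j$;
- a pipe $d_jp_{j+1}$ of capacity $2G/\epsilon_{j+1}$, and a link $c_jp_{j+1}$, for each $j<r$;
- links from $d_r$ to the first inlet and from $c_r$ to the second inlet.

Before the pass, all its nodes have label $\omega$ and its arcs carry nothing.

The first step has parameters $(2\epsilon_r,2G)$. In it, $c_j$, the tails of bank $j$, and $p_j$ (for $j>1$) rise by $\epsilon_j$. The heads of bank $j$ and $d_j$ rise by $2\epsilon_j$. Mass $2G$ passes from the highway of $p_1$ through all the banks in order, and every pipe of the pass is full. Each battery ends the step with balance equal to its duration.

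In the second step the batteries and the nodes $d_j$ stand still. Define
$$Y_1=4G,\qquad Y_{j+1}=Y_j(1+\epsilon_j/\epsilon_{j+1}),\qquad \Delta_j=Y_j\epsilon_j/(2G).$$
Then $4G\le Y_j\le11G$ and $2\epsilon_j\le\Delta_j\le6\epsilon_j$. The step has parameters $(\Delta_r,Y_r)$. In it, $c_j$ and $p_{j+1}$ rise by $\Delta_j$, and mass $Y_j$ passes through $p_jc_j$ and the link $c_jp_{j+1}$, or the link to the inlet if $j=r$. The pipe $d_jp_{j+1}$ carries $2G\Delta_j/\epsilon_{j+1}=Y_{j+1}-Y_j$ from the highway of $d_j$. So flow is conserved and all pipes are full. The nodes $p_j,c_j,d_j$ never rise again.

*Discharge $i$.* This step has parameters $(\delta_{4L},X_i)$. The tail of each battery $(i,g,k)$ rises by $2\delta_k$, and its head by $\delta_k$. Each of the $L$ chains carries $X_i/L$, so its batteries are full, and their balances fall to zero. The two ends of every chain link rise equally, since $R=2\delta_1$ and $\delta_k=2\delta_{k+1}$. These nodes never rise again.

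*The conditions.* Condition (S1) follows from the rises and flows just listed. We check the links.

The links $c_ja$ have transit time zero, because $a$ rises by $3\epsilon_j$ from the start of its pass and $c_j$ has by then risen by $\epsilon_j+\Delta_j\ge3\epsilon_j$. The links $bd_j$ also have transit time zero. Both kinds are indifferent until the end of the first step. The link $c_jp_{j+1}$ is indifferent from then on.

Before the discharges, no added node rises faster than $\omega$. So these nodes, and the stationary $y_i$, remain ready, and the links to the inlets are indifferent when used.

Consider a chain link into a battery tail $a$. Until the pass of $a$, we have $\ell_a=\omega$ and the tail of the link is ready. In the first step of that pass, $a$ rises while the tail of the link stands still. Afterwards their difference is constant. So the link is indifferent from the end of that step on. This proves (S2).

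For (S3), only the nodes $a$ and $d_j$ are not heads of pipes. They are covered first by $c_ja$ and $bd_j$, and then by the chain link and the highway.

*Length.* A pass has length at most $8\epsilon_r+13G/\kappa$. Summed over all passes, the values $\epsilon_r$ total at most $\sum_{k\le K}\delta_k+L\sum_{k>K}\delta_k\le2R$. There are $K$ passes with $G=X$, and at most $L(K+4)$ others. The discharges have total length $N2^{-4L}R+X/\kappa\le R+X/\kappa$. □

## B.3 Proof of Proposition 12

*Proof.* A jump equals 1 with probability $1/2$, so $\mu_{i+1}\ge\mu_i/2$. A jump that is at least $k$ equals $k$ with probability at least $1/P$. Applying this to the jump that first reaches or passes $i+1$ gives $\mu_{i+1}\ge C/P$.

Let $\xi=\sum_{i<N}\mu_i/C$ be the expected number of jumps. The mean jump is $\sum_{k\le P}1/k\ge L/2$, and the untruncated walk stops below $N+P$. Wald's identity gives $\xi\le4N/L$, which yields the bounds on the shafts and on $\sum_iX_i$. We also have $\xi\ge N/P\ge P$.

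View the walk as a random path from $z_0$ to $z_N$, in which a jump of $k$ from $i$ leaves by the link at $z_{i,k}$. It uses each pipe $e$, other than the shafts, with probability $\nu_e/C$.

*Rigid blocks.* Suppose that a rigid block passes flow $\psi_1$ to $z_N$ and flow $\psi_2$ to its shafts, where $\psi_1+\psi_2\le C\zeta'/2$. Route $\psi_1$ according to the law of the walk. This puts load $\psi_1\nu_e/C$ on $e$.

To route $\psi_2$, send $\psi_2/\xi$ along the prefix of the walk up to each visited $z_i$ with $i<N$, continue to $y_i$, and take expectations. Each shaft receives flow in proportion to its capacity. Given that the walk uses $e$, the expected number of later visits is at most $\xi$. Also $\mu_i\le P\nu_e$ for each pipe $e$ between $z_i$ and $z_{i,P}$. So the load on $e$ is at most $(\psi_2/\xi)(\xi+P)\nu_e/C\le2\psi_2\nu_e/C$. The total load is at most $\nu_e\zeta'$, as (S1) requires.

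Outside strokes, all flow enters at the first valve after the finished blocks. Its tail is $s$ or is supplied by a highway, and it is full by the definition of $\zeta'$. The later valves and blocks receive at most $C\zeta'/2$.

*Strokes.* In step $i$, the path from $z_i$ to $y_i$ is full with mass $\mu_i\eta$. Its balances are nonnegative, by assumption 1 and because the rises increase along it.

If $\phi_i>0$, add a pipe $z_iz_{i+1}$ of capacity $\phi_i$. It is full in step $i$ and carries nothing at other times. Route its flow onwards by the walk started at $i+1$. By the Markov property, this walk uses a pipe $e$ with probability at most $\nu_e/\mu_{i+1}$. So assumption 2 gives (S1) in this block and in the later rigid ones. Pipes belonging to earlier steps have stationary heads and carry nothing.

Finally, the label of $z_{\min(i+k,N)}$ never exceeds that of $z_{i,k}$, so their link has transit time zero. It carries flow only while both labels equal $\zeta$ and are rising. The nodes $z_{i+1}$ and $z_{i,1}$ always have the same label, which gives (S3). □

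# C Proofs for Section 5

## C.1 Proof of Proposition 13

*Proof.* We drop $\sigma$ from the notation. Join $v$ to $t$ by a pipe of capacity $\beta W$, which is always full. Add a conveyor of capacity $C=\beta^2W$, with a link from its end node to $v$. Add a spine of capacity $4\beta^3W$ at $t$.

The intakes of block $j$ have label $\min(\theta,\theta_j)$ until its stroke. They have links to a new node with label $\min(\theta,\theta_j)$, which has a highway and a pipe to $t$. The capacity of that pipe is the total capacity of the shafts of the block. It is always full, being fed by the shafts until $\theta_j$ and by the highway afterwards. The total shaft flow in blocks with $\theta_j>\theta$ is
$$\psi(\theta)\le4J\beta C/L\le\beta W .$$
The flow into $t$ is constant and is $O(\beta^3W)$.

At time $\theta_j$ the intakes of block $j$ are ready for the spine at $t$. We then start a pump, for a stroke of height $H=h_j-\zeta(\theta_j)$.

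The spine at $v$ supplies flow $W\omega'$, and we define $\omega\le\zeta$ by two rules.

- If $\omega=\zeta$ and no stroke is in progress, both labels rise at speed $(\beta W+\psi)/(W+C/2)$, which lies in $(0,4/\beta]$. The link to $v$ carries $\beta W-W\omega'\ge0$.
- Otherwise $\omega'=\beta$ and the link carries nothing. Outside strokes we then have $\zeta'=2\psi/C\le2/\beta$.

In both cases flow is conserved at $v$, and $\zeta'$ obeys the rule for conveyors. In step $i$ of a stroke,
$$1/\zeta'=4^{-L}+\mu_i/(4\beta^3W)\le1/(2\beta).$$
So $\omega\le\zeta$ is preserved, and the link to $v$ has transit time zero. In that step, $\phi_i=\psi/\zeta'$ is constant, and
$$\phi_i\le\beta W4^{-L}+\mu_i/(4\beta^2)\le\min(C/2,\mu_{i+1}).$$
This is assumption 2 of Proposition 12.

We prove the bounds by induction on $j$. We have $K<h_j-h_{j-1}\le3K$, so $0<H\le3K$. By (2), the pump ends by time $\theta_j+O(1/A)$, and then $\zeta\ge h_j$. Since $\omega'=\beta$ whenever $\omega<\zeta$, the label $\omega$ reaches $h_j$ within a further $3K/\beta=3/A$.

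Outside strokes, $\zeta$ rises by at most $6K\cdot4/\beta=24/A$ before $\theta_1$, and by at most as much between $\theta_j$ and $\theta_{j+1}$. Hence $\omega(\theta_{j+1})\le\zeta(\theta_{j+1})\le h_j+24/A$. For large $A$ this proves the stated bounds.

Finally, $\theta_j\ge h_j+2K$. So $\omega\le\zeta<\theta$ for all $\theta>0$, and the intakes are above $\zeta+H$ when their stroke starts. This gives (S1) for the pipe $vt$, and assumption 1 of Proposition 12. □

## C.2 Proof of Proposition 14

*Proof.* Fix a low type $\sigma$, put $C=W_\sigma L/\beta^2$, and write $h_j$ and $\theta_j$ for its heights and times. We show by induction that stroke $j$ can be completed before time $\theta_j$, leaving $\zeta=h_j$. Until it is used, each block's intakes have label $\zeta$ and its shafts carry nothing. No flow is taken from the end node.

Let $\sigma'$ be obtained by increasing $\sigma_j$ by one, and write $\omega=\omega_{\sigma'}$. Its spine has capacity $\kappa=W_\sigma/2$. The two types have the same heights and times in all rounds before $j$.

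We claim that the intakes of block $j$ are ready when $\omega=h_{j-1}+\frac14$. Let $i<j$. Between the ends of strokes $i-1$ and $i$ we have $\theta\le\theta_i$ and $\zeta\ge h_{i-1}$, where stroke $0$ is taken to end at time $0$. Proposition 13 then gives $\omega\le h_{i-1}+\frac14\le\zeta+\frac14$. In particular, stroke $j-1$ ends before $\omega$ reaches $h_{j-1}+\frac14$. After that stroke $\zeta=h_{j-1}$. So $\omega-\zeta\le\frac14$ up to the moment in question, with equality at that moment, which proves the claim.

Let $\Delta=h_j-h_{j-1}\le3K$, and let $S\le4\beta C/L$ be the total capacity of the shafts of the block. Schedule a step with parameters $(\Delta,S\Delta)$, and link the intakes to its inlet. In this step the intakes rise to $h_j$ and the shafts are full. Meanwhile $\zeta$ rises by $2S\Delta/C<\Delta$. The length of the step is at most $\Delta+24/A$.

The intakes are still ready, because they rose no faster than $\omega$. We now run a pump, for a stroke of height $H=h_j-\zeta$. Both assumptions of Proposition 12 hold, with $\phi_i=0$. By (2), the pump has length $O(1/A)$. For large $A$, it therefore ends before $\omega$ reaches
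$$h_j+1=h_j(\sigma').$$
By Proposition 13, this happens no later than $\theta_j(\sigma')+\frac14=\theta_j-\frac34$. This completes the induction.

The steps just scheduled lie in the interval $[h_{j-1}(\sigma'),h_j(\sigma')]$ of the spine of $\sigma'$. The pair $(\sigma',j)$ determines $\sigma$, so different conveyors never compete for a spine. A spine delivers the same flow however its steps are chosen, so the flow into $t$ is unchanged.

For $\theta\le\theta_1$ we have $\theta\le6K$. For $\theta_j\le\theta\le\theta_{j+1}$ we have $\zeta\ge2Kj$ and $\theta\le2K(j+3)$. Hence $\theta-\zeta\le6K$ throughout. □

## C.3 Proof of Theorem 15

*Proof.* Combine Proposition 13, for all types, with Proposition 14. Add a link that carries no flow from the end node of each conveyor of Proposition 14 to $t$. These links have transit time at most $6K$.

The graph is acyclic. After $s$, we list all conveyors, then the spines at the nodes $v_\sigma$, and then the remaining nodes, with $t$ last. Each spine is listed together with its pumps, in the order of its steps. We have therefore constructed a script. It has $K^J2^{O(L)}=2^{O(L)}$ arcs.

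The weights of all types sum to at most 1, so the value of the flow is $U=O(\beta^3)$. The weights of the low types sum to $(1-2/L)^J\ge1/2$.

A conveyor of capacity $C$ carries a static flow of value $C/2$ to its end node with zero transit time, routed by the random walk in each block. Hence there is a static $s$–$t$ flow of value $F\ge L/(4\beta^2)$ whose paths all have transit time at most $6K$.

Apply Proposition 8, with the inflow rate and the link capacities at least $F$. The equilibrium makespan is at least $T-1\ge2KJ$. Theorem 2 gives
$$T^*\le6K+UT/F=6K+O(\beta^5KJ/L)=O(K).$$
The ratio is $\Omega(J)$, which is $\Omega(L/K^5)$ because $A$ is fixed. Given a large $n$, take the largest $K$ for which our bound $2^{O(L)}$ on the number of arcs is at most $n$. Then $L=\Theta(\log n)$ and $K=\Theta(\log\log n)$, and the theorem follows. □
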